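\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\Tr}{\mathcal{T}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\vol}{\operatorname{vol}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\begin{document}

\title{The sharp entropy bound for geodesic currents\\ on compact hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every geodesic current $C$ of length one on a closed hyperbolic surface $X$, ergodic or not, satisfies $h_X(C)\leq \pi\sqrt{|\chi(X)|\, i(C,C)}$. Equality holds exactly for measured laminations and for the normalized Liouville currents of hyperbolic metrics. We deduce the exact growth rate of the number of closed geodesics of length at most $T$ with $i(\gamma,\gamma)\leq \epsilon T^2$, and the exact exponent for the number of topological types of curves with bounded self-intersection number.
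\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $X$ is a closed oriented hyperbolic surface of genus $g$, and $|\chi|=2g-2$. This paper determines how large the entropy of a geodesic current on $X$ can be under a bound on its self-intersection number, and identifies the extremal currents. Two sharp counting results for closed geodesics follow.

\paragraph{Geodesic currents.} We regard a \textit{geodesic current} $C$ as a finite measure on the unit tangent bundle $T_1(X)$ preserved by the geodesic flow and by the flip $v\mapsto -v$. Its total mass is its length $\ell_X(C)$. When $\ell_X(C)=1$, we write $h_X(C)$ for its measure-theoretic entropy. Bonahon's intersection form is denoted by $i(-,-)$; for a closed geodesic $\gamma$, the number $i(\gamma,\gamma)$ is \textit{twice} the number of double points. Each point $Y$ of Teichm\"uller space has a Liouville current $L_Y$. These notions are reviewed in \S\ref{sec: geod}.

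Torkaman \cite{Tor} proved that an ergodic current of length one satisfies
$$
h_X(C)\leq b_g\sqrt{i(C,C)}\,\Big|\log \frac{b_X}{\sqrt{i(C,C)}}\Big|,
$$
where $b_g\leq 385(g-1)$ and $b_X$ depends on the genus and the systole. She asked whether small self-intersection forces small entropy for non-ergodic currents too. A recent counting estimate of Parlier \cite{Par}, inserted in her argument, improves the right side to $\pi\sqrt{2(|\chi|+1)\,i(C,C)}$, again for ergodic currents. Our main result is the optimal inequality, for all currents.

\begin{Thm}\label{thm: main}
Every geodesic current $C$ with $\ell_X(C)=1$ satisfies
$$
h_X(C)\leq \pi\sqrt{|\chi|\, i(C,C)}.
$$
Equality holds if and only if $i(C,C)=0$ or $C=L_Y/\ell_X(L_Y)$ for some hyperbolic metric $Y$. Moreover, for every $\epsilon\geq 0$,
$$
\max\{h_X(C) : \ell_X(C)=1,\ i(C,C)\leq \epsilon\}=\min\{1,\pi\sqrt{|\chi|\epsilon}\}.
$$
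\end{Thm}

The proof has two steps.

\paragraph{Step $1$: one ideal triangle.} Fix an ideal triangle in $\mathbb H$ and one of its sides; call this choice $\theta$. A geodesic leaving through that side came in through one of the other two. We let $E(\theta)$ be the entropy of this binary choice given the forward endpoint, and $Q(\theta)$ the mass of crossing pairs of geodesics that made different choices. We show that
$$
E(\theta)\leq Q(\theta)+\frac{\pi^2}{6}.
$$
Equality implies the cross-ratio identity by which Bonahon characterized Liouville currents. See \S\ref{sec: triangle}.

\paragraph{Step $2$: averaging over all triangles.} The space of all $\theta$, modulo $\pi_1(X)$, carries a Haar measure of total mass $6|\chi|$. Using a randomly placed copy of the Farey triangulation, we show that $Q$ integrates to $i(C,C)$ and that $E$ integrates to at least $2\ell_X(C)h_X(C/\ell_X(C))$. Step $1$ is not homogeneous in $C$, and optimizing over the multiples of $C$ gives Theorem \ref{thm: main}. See \S\ref{sec: triangle} and \S\ref{sec: entropy}.

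\paragraph{Counting closed geodesics.} Closed geodesics are primitive and unoriented. Let $P_\epsilon(T)$ be the number of closed geodesics with $\ell_X(\gamma)\leq T$ and $i(\gamma,\gamma)\leq \epsilon T^2$. Define $P'_\epsilon(T)$ in the same way with the stronger condition $i(\gamma,\gamma)\leq \epsilon\,\ell_X(\gamma)^2$. Define $P''_\epsilon(T)$ like $P_\epsilon(T)$, but allowing $\gamma$ to be a finite sum of distinct closed geodesics. Thus $P'_\epsilon\leq P_\epsilon\leq P''_\epsilon$.

\begin{Thm}\label{thm: count}
For every $\epsilon>0$,
$$
\lim_{T\to\infty}\frac{\log P_\epsilon(T)}{T}=\min\{1,\pi\sqrt{|\chi|\epsilon}\}.
$$
The same holds for $P'_\epsilon$ and $P''_\epsilon$.
\end{Thm}

Parlier \cite{Par} asked whether this rate, divided by $\sqrt\epsilon$, converges as $\epsilon\to0$ to his lower bound. Theorem \ref{thm: count} answers this affirmatively for closed surfaces. (He counts double points, so our $\epsilon$ is twice his.)

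Next, let $\mathcal O(K)$ be the number of mapping class group orbits of closed geodesics with $i(\gamma,\gamma)\leq K$. Aougab and Souto \cite{AS} showed that $\log \mathcal O(K)/\sqrt K$ lies asymptotically between $\pi\sqrt{|\chi|}$ and $4\sqrt{2|\chi|}$. Their lower bound is the true value.

\begin{Thm}\label{thm: types}
We have $\displaystyle\lim_{K\to\infty}\frac{\log\mathcal O(K)}{\sqrt K}=\pi\sqrt{|\chi|}$.
\end{Thm}

\paragraph{Question.} For $\epsilon>1/(\pi^2|\chi|)$, what is the largest entropy of a current of length one with $i(C,C)\geq\epsilon$? Our method does not address this opposite constraint, for which the answer depends on $X$.

\paragraph{Notes and references.} The case $i(C,C)=0$ of Theorem \ref{thm: main} goes back to Birman and Series \cite{BS}, and earlier counting bounds are due to Sapir \cite{Sap1,Sap2}. For the Liouville current of a negatively curved Riemannian metric, Theorem \ref{thm: main} becomes Katok's inequality $h_{\rm Liouville}^2\cdot{\rm area}\leq 2\pi|\chi|$ \cite{Kat}.

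The idea of sorting strands by their forward endpoints appears in \cite{Tor}. Parlier \cite{Par} records the sorted strands as binary words on a trivalent spine and bounds the number of words by counting partitions. Step $1$ is a continuous counterpart of that count; it is the classical variational problem for the limit shape of a random partition \cite{Ver,Shl}. Two things lead from there to the sharp constant. The flip symmetry of a current accounts for the factor $\sqrt2$. Averaging over all ideal triangles, in the spirit of Thurston's smearing \cite[Ch.~6]{Thu}, avoids puncturing $X$ and also gives the equality case. The lower bound in Theorem \ref{thm: count} is a variation on Lalley's work \cite{Lal}, which is used in the same way in \cite{AS,Par}.

\section{Geodesic currents}\label{sec: geod}

This section fixes normalizations; the basic reference is \cite{Bon}.

Write $X=\mathbb H/\Gamma$ with $\Gamma\subset G={\rm PSL}_2(\mathbb R)$, and let $f_t$ be the geodesic flow. An oriented geodesic of $\mathbb H$ is given by its backward and forward endpoints $x,y\in S^1$. The lift of a current $C$ to $T_1(\mathbb H)$ has the form
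$$
\tfrac12\, d\hC(x,y)\,dt,
$$
where $\hC$ is a Radon measure on the space of oriented geodesics, invariant under $\Gamma$ and under exchanging $x$ and $y$. If $C$ is a closed geodesic, $\hC$ gives mass one to each oriented lift. The measure $\hC$ does not depend on the hyperbolic metric, which is how currents on different hyperbolic surfaces are identified.

\paragraph{Intersection number.} Let $\mathcal J$ be the set of quadruples $(x_1,x_2,x_3,x_4)$ of distinct points of $S^1$ in counterclockwise order, with the measure $d\omega=d\hC(x_1,x_3)\,d\hC(x_2,x_4)$. Flip invariance makes $\omega$ invariant under cyclic shifts of the quadruple. One double point corresponds to four quadruples, so
\begin{equation}\label{eq: int}
\omega(\Gamma\backslash\mathcal J)=2\,i(C,C).
\end{equation}
The form $i(-,-)$ is bilinear, nonnegative and continuous.

\paragraph{Liouville currents.} In the boundary coordinate of $Y$ we have $d\widehat L_Y=dx\,dy/(x-y)^2$. Bonahon proved that $i(L_Y,C)=\ell_Y(C)$, that $i(L_Y,L_Y)=\pi^2|\chi|$, and that $Y\mapsto L_Y$ is continuous and proper. In particular, $\ell_X(L_Y)$ takes every value in $[\pi^2|\chi|,\infty)$. Below, $(a,b)$ and $[a,b]$ denote counterclockwise arcs of $S^1$.

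\begin{Prop}[{Bonahon \cite[Thm.~13]{Bon}}]\label{prop: bonahon}
A current $C$ equals $L_Y$ for some $Y$ if and only if
\begin{equation}\label{eq: bonahon}
e^{-\hC([a,b]\times[c,d])}+e^{-\hC([b,c]\times[d,a])}=1
\end{equation}
for all $(a,b,c,d)\in\mathcal J$.
\end{Prop}

\paragraph{Homogeneous entropy.} Set $H(C):=\ell_X(C)\,h_X(C/\ell_X(C))$ and $H(0):=0$. Since entropy is affine, $H$ is additive and homogeneous. The geodesic flows of two hyperbolic metrics are time changes of one another, so Abramov's formula \cite{Abr} shows that $H(C)$ does not depend on $X$. Computing on $Y$, where normalized Liouville measure has entropy one, we get
\begin{equation}\label{eq: liouville}
H(L_Y)=i(L_Y,L_Y)=\pi^2|\chi|.
\end{equation}

\paragraph{Diffuse currents.} We call $C$ \textit{diffuse} if, for every $z\in S^1$, the geodesics ending at $z$ form a $\hC$-null set. The following fact is standard.

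\begin{Lem}\label{lem: diffuse}
Every current is a sum $C=C_0+C_1$ of currents, where $C_0$ is diffuse and $H(C_1)=0$.
\end{Lem}

\begin{proof}
Let $C_1$ be the restriction of $C$ to the countably many periodic orbits, so that $H(C_1)=0$. Suppose that $\hC_0(Z\times\{z\})>0$ for a compact set $Z\subset S^1\setminus\{z\}$. The geodesics in $Z\times\{z\}$ are asymptotic and $X$ is compact. Hence there are infinitely many $\phi\in\Gamma$ for which all geodesics in $\phi(Z\times\{z\})$ meet one fixed ball. These translates have equal positive mass and lie in a compact set, so two of them overlap.

Thus $z$ is fixed by a nontrivial element of $\Gamma$; let $z'$ be its other fixed point. The measure $\hC_0(\,\cdot\times\{z\})$ is invariant under this element and finite near $z'$, so it is concentrated at $z'$. But the geodesic from $z'$ to $z$ covers a periodic orbit, which has no $C_0$-mass. This is a contradiction.
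\end{proof}

\section{Ideal triangles and self-intersection}\label{sec: triangle}

In this section, $C$ is a diffuse current of arbitrary length.

\paragraph{One triangle.} Let $\Tr$ be the set of triples $\theta=(a,b,c)$ of distinct points of $S^1$ in counterclockwise order. Given $\theta$, define two non-atomic Radon measures on the arc $(c,a)$ by
$$
\alpha(Z):=\hC((a,b)\times Z),\qquad \beta(Z):=\hC((b,c)\times Z).
$$
With $\eta(p):=-p\log p-(1-p)\log(1-p)$, put
$$
E(\theta):=\int \eta\Big(\frac{d\alpha}{d(\alpha+\beta)}\Big)\,d(\alpha+\beta),\qquad
Q(\theta):=(\alpha\times\beta)\{(y,y') : y\text{ precedes }y'\text{ in }(c,a)\}.
$$
Equivalently, $Q(\theta)$ is the $\omega$-measure of the set of quadruples in $\mathcal J$ satisfying
\begin{equation}\label{eq: position}
x_1\in(a,b),\qquad x_2\in(b,c),\qquad x_3,x_4\in(c,a).
\end{equation}

\begin{Prop}\label{prop: local}
For every $\theta\in\Tr$ we have $E(\theta)\leq Q(\theta)+\pi^2/6$. If both sides are finite and equal, then \eqref{eq: bonahon} holds for every $d\in(c,a)$.
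\end{Prop}

\begin{proof}
If $\alpha$ or $\beta$ vanishes, then $E(\theta)=0$ and the inequality is strict. So assume that neither vanishes. For $d\in(c,a)$ let
$$
u_1(d):=\hC([a,b]\times[c,d]),\qquad u_2(d):=\hC([b,c]\times[d,a]).
$$
These are masses of compact sets, hence finite. Since $C$ is diffuse, they equal $\alpha((c,d))$ and $\beta((d,a))$ and are continuous in $d$.

The function $t=u_1-u_2$ is nondecreasing and injective outside an $(\alpha+\beta)$-null set. It carries $\alpha+\beta$ to Lebesgue measure on an open interval containing $0$. Write the image of $\alpha$ as $p(t)\,dt$. Extend $p$ by $0$ to the left of the interval and by $1$ to the right, and let $q=1-p$. Then
$$
E(\theta)=\int_{\mathbb R}\eta(p(t))\,dt,\qquad Q(\theta)=\iint_{s<t}p(s)q(t)\,ds\,dt .
$$
Evaluating $u_1$ and $u_2$ at a point where $t=0$ gives
$$
\kappa:=\int_{-\infty}^0p=\int_0^\infty q<\infty.
$$
Split the integral for $Q(\theta)$ into the regions $s<t<0$, $\,0<s<t$ and $s<0<t$. Their contributions are $\int_{-\infty}^0|t|p(t)\,dt-\kappa^2/2$, $\,\int_0^\infty tq(t)\,dt-\kappa^2/2$ and $\kappa^2$. Therefore
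\begin{equation}\label{eq: Q}
Q(\theta)=\int_{-\infty}^0|t|\,p(t)\,dt+\int_0^\infty t\,q(t)\,dt.
\end{equation}

For $r\in[0,1]$ and $s\geq0$, strict concavity of $\eta$ gives
$$
\eta(r)\leq rs+\log(1+e^{-s}),
$$
with equality only when $r=1/(1+e^s)$. Apply this with $s=|t|$, taking $r=p(t)$ for $t<0$ and $r=q(t)$ for $t>0$. Since $\eta(p)=\eta(q)$, integrating and using \eqref{eq: Q} yields
$$
E(\theta)\leq Q(\theta)+2\int_0^\infty\log(1+e^{-s})\,ds=Q(\theta)+\frac{\pi^2}{6}.
$$
If both sides are finite and equal, then $p(t)=1/(1+e^{-t})$ almost everywhere. It follows that $u_1=\log(1+e^{t})$ and $u_2=\log(1+e^{-t})$, so $e^{-u_1}+e^{-u_2}=1$.
\end{proof}

\paragraph{A random triangulation.} The group $G$ acts simply transitively on $\Tr$. Let $d\theta$ be Haar measure on $\Tr\cong G$, normalized so that ${\rm PSL}_2(\mathbb Z)$ has covolume one. The modular surface has area $\pi/3$, so
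\begin{equation}\label{eq: vol}
\vol(\Gamma\backslash\Tr)=\frac{2\pi|\chi|}{\pi/3}=6|\chi|.
\end{equation}

Let $\tau$ be the image of the Farey triangulation of $\mathbb H$ under a Haar-random element of $G/{\rm PSL}_2(\mathbb Z)$. The law of $\tau$ is $G$-invariant, and any given point of $S^1$ is almost surely not a vertex of $\tau$. We write $\theta\in\tau$ when $\theta$ spans a triangle of $\tau$. The group ${\rm PSL}_2(\mathbb Z)$ acts simply transitively on the triples in $\Tr$ that span Farey triangles. So, by unfolding, every Borel function $F\geq0$ on $\Tr$ satisfies
\begin{equation}\label{eq: unfold}
\int_{\Tr}F\,d\theta=\mathbb E\sum_{\theta\in\tau}F(\theta).
\end{equation}

\begin{Prop}\label{prop: Q}
We have $\displaystyle\int_{\Gamma\backslash\Tr}Q\,d\theta=i(C,C)$.
\end{Prop}

\begin{proof}
For $\mathbf x\in\mathcal J$, let $W(\mathbf x)$ be the Haar measure of the set of $\theta$ satisfying \eqref{eq: position}. The subset of $\Tr\times\mathcal J$ defined by \eqref{eq: position} is $\Gamma$-invariant. Measuring its quotient with a fundamental domain in either factor gives
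$$
\int_{\Gamma\backslash\Tr}Q\,d\theta=\int_{\Gamma\backslash\mathcal J}W\,d\omega.
$$

Fix $\mathbf x$. Almost surely, $x_1,\dots,x_4$ are four distinct ends of the tree dual to $\tau$. This tree is planar and trivalent, so exactly one of the following holds:
\begin{enumerate}
\item an edge separates $\{x_1,x_2\}$ from $\{x_3,x_4\}$;
\item an edge separates $\{x_2,x_3\}$ from $\{x_4,x_1\}$.
\end{enumerate}
A triple $\theta\in\tau$ satisfying \eqref{eq: position} corresponds to a vertex that is the center of both tripods $x_1x_2x_3$ and $x_1x_2x_4$. There is exactly one such triple in the first case, and none in the second. By \eqref{eq: unfold}, $W(\mathbf x)$ is the probability of the first case, and hence
$$
W(x_1,x_2,x_3,x_4)+W(x_2,x_3,x_4,x_1)=1.
$$
Since $\omega$ is invariant under the cyclic shift, $\int_{\Gamma\backslash\mathcal J}W\,d\omega=\frac12\,\omega(\Gamma\backslash\mathcal J)$. This is $i(C,C)$ by \eqref{eq: int}.
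\end{proof}

\section{Measure-theoretic entropy}\label{sec: entropy}

We now relate $E$ to the entropy, and then prove Theorem \ref{thm: main}.

\paragraph{Conditional measures.} Let $C$ be a nonzero current. Choose a probability measure $\rho$ on $S^1$ with the same null sets as the projection of $\hC$ to the forward endpoint, and disintegrate:
$$
d\hC(x,y)=d\nu_y(x)\,d\rho(y).
$$
Here $\nu_y$ is a Radon measure on $S^1\setminus\{y\}$. By uniqueness of disintegration, $\phi_*\nu_y$ is a positive multiple of $\nu_{\phi y}$ for all $\phi\in\Gamma$ and almost every $y$.

The stable horocycle of a vector with forward endpoint $y$ is smoothly parametrized by $x\in S^1\setminus\{y\}$. In this parameter, $\nu_y$ is, up to scale, the conditional measure of $C$ on the horocycle. The flow contracts stable horocycles at rate one, so the entropy formula of Ledrappier and Young takes the following form. It does not require ergodicity.

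\begin{Prop}[{\cite[\S7]{LY}; see also \cite[\S7]{EL}}]\label{prop: LY}
For $C$-almost every $v$, with endpoints $x$ and $y$, the limit
$$
D(v):=\lim_{r\to0}\frac{\log\nu_y(B(x,r))}{\log r}
$$
exists, and $\int_{T_1(X)}D\,dC=H(C)$.
\end{Prop}

\begin{Prop}\label{prop: E}
If $C$ is diffuse, then $\displaystyle\int_{\Gamma\backslash\Tr}E\,d\theta\geq 2H(C)$.
\end{Prop}

\begin{proof}
Let $\theta=(a,b,c)$, and consider a geodesic from $x\in(a,c)\setminus\{b\}$ to $y\in(c,a)$. Let $A$ be whichever of the arcs $(a,b)$ and $(b,c)$ contains $x$, and put
$$
I(\theta;x,y):=\log\frac{\nu_y((a,c))}{\nu_y(A)}\geq0.
$$
This function is $\Gamma$-invariant almost everywhere. Since $C$ is diffuse, the density $d\alpha/d(\alpha+\beta)$ at $y$ is $\nu_y((a,b))/\nu_y((a,c))$. Consequently,
$$
E(\theta)=\int_{(a,c)\times(c,a)}I(\theta;x,y)\,d\hC(x,y).
$$

For $v\in T_1(\mathbb H)$ with endpoints $x,y$ and for $T>0$, let $J_T(v)$ be the integral of $I(\theta;x,y)\,d\theta$ over those $\theta$ for which $x\in(a,c)$, $y\in(c,a)$, and $f_t(v)$ crosses the side $ac$ at a time $t\in(-T,0]$. We integrate this integrand over $\Gamma\backslash(\Tr\times T_1(\mathbb H))$ against $d\theta\times\frac12\,d\hC\,dt$. Using a fundamental domain in either factor, we obtain
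\begin{equation}\label{eq: transport}
\frac T2\int_{\Gamma\backslash\Tr}E\,d\theta=\int_{T_1(X)}J_T\,dC.
\end{equation}

Fix a vector $v$ for which $D(v)$ exists and $x$ lies in the support of $\nu_y$; almost every $v$ qualifies. Choose upper half-plane coordinates in which $f_t(v)$ is based at $e^t\sqrt{-1}$. Then $x=0$, $y=\infty$, and $\nu:=\nu_y$ is a Radon measure on $\mathbb R$.

Almost surely, this geodesic crosses a bi-infinite, locally finite sequence of edges of $\tau$. These edges span an increasing sequence of bounded open intervals $V_k\ni0$. The $k$-th edge is the side $ac$ of exactly one triple $\theta_k\in\tau$ with $(a,c)=V_k$. For this triple $A=V_{k-1}$, so
$$
I(\theta_k;x,y)=\log\nu(V_k)-\log\nu(V_{k-1}).
$$
Let $U_t$ be the interval spanned by the last edge crossed at or before time $t$. The sum in \eqref{eq: unfold} telescopes, and we get
$$
J_T(v)=\mathbb E\,\log\frac{\nu(U_0)}{\nu(U_{-T})}.
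$$

The law of $\tau$ is invariant under dilations, so $U_{-T}$ has the same law as $e^{-T}U_0$. Given $\delta\in(0,1/2)$, choose $R$ such that $[-1/R,1/R]\subset U_0\subset[-R,R]$ with probability at least $1-\delta$. The random variable inside the expectation is nonnegative, so for large $T$,
$$
J_T(v)\geq(1-2\delta)\log\frac{\nu([-1/R,1/R])}{\nu([-Re^{-T},Re^{-T}])}.
$$
Letting $T\to\infty$ and then $\delta\to0$ gives $\liminf_{T\to\infty} J_T(v)/T\geq D(v)$. Now divide \eqref{eq: transport} by $T$, and apply Fatou's lemma and Proposition \ref{prop: LY}.
\end{proof}

\textbf{Proof of Theorem \ref{thm: main}.} For a diffuse current $C$, Propositions \ref{prop: E}, \ref{prop: local} and \ref{prop: Q}, together with \eqref{eq: vol}, give
\begin{equation}\label{eq: chain}
2H(C)\leq\int_{\Gamma\backslash\Tr}E\,d\theta\leq\int_{\Gamma\backslash\Tr}\Big(Q+\frac{\pi^2}{6}\Big)\,d\theta=i(C,C)+\pi^2|\chi|.
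\end{equation}
Applied to $sC$, this reads $2H(C)\leq s\,i(C,C)+\pi^2|\chi|/s$. The infimum over $s>0$ gives $H(C)\leq\pi\sqrt{|\chi|\,i(C,C)}$. For a general current $C=C_0+C_1$ as in Lemma \ref{lem: diffuse}, we get
\begin{equation}\label{eq: general}
H(C)=H(C_0)\leq\pi\sqrt{|\chi|\,i(C_0,C_0)}\leq\pi\sqrt{|\chi|\,i(C,C)},
\end{equation}
which is the desired inequality.

Equality holds when $i(C,C)=0$, and by \eqref{eq: liouville} it holds for multiples of $L_Y$. Conversely, suppose that equality holds in \eqref{eq: general} and that $i(C,C)>0$. Rescale $C$ so that $i(C,C)=\pi^2|\chi|$. Then $H(C_0)=i(C_0,C_0)=\pi^2|\chi|$, so both inequalities in \eqref{eq: chain} are equalities for $C_0$. Hence $E=Q+\pi^2/6<\infty$ almost everywhere on $\Tr$.

By Proposition \ref{prop: local}, $C_0$ satisfies \eqref{eq: bonahon} for almost every $(a,b,c)$ and every $d\in(c,a)$. As $C_0$ is diffuse, the left side of \eqref{eq: bonahon} is continuous on $\mathcal J$, so the identity holds everywhere. Proposition \ref{prop: bonahon} gives $C_0=L_Y$ for some $Y$. Since $i(C,C)=i(C_0,C_0)$, we have $\ell_Y(C_1)=i(C_0,C_1)=0$. Thus $C_1=0$.

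Finally, for any $\lambda\geq1$ choose $Y$ with $\ell_X(L_Y)=\lambda\pi^2|\chi|$. The current $C=L_Y/\ell_X(L_Y)$ has
\begin{equation}\label{eq: family}
h_X(C)=\frac1\lambda,\qquad i(C,C)=\frac{1}{\lambda^2\pi^2|\chi|}.
\end{equation}
The topological entropy of the flow is one, so these currents, and the measured laminations for $\epsilon=0$, attain the stated maximum.
\qed

\section{Counting closed geodesics}\label{sec: count}

This section contains the proofs of Theorems \ref{thm: count} and \ref{thm: types}. From now on, $c$ denotes a constant that depends only on $X$ and may change from line to line.

\paragraph{Large deviations.} We use Huber's theorem \cite{Bus}, by which there are $e^{T+o(T)}$ closed geodesics of length at most $T$, and the following result.

\begin{Prop}[Kifer \cite{Kif}]\label{prop: kifer}
Let $Z$ be a nonempty closed set of flow-invariant probability measures on $T_1(X)$. The number of periodic orbits of length at most $T$ whose normalized arclength measure lies in $Z$ is at most $\exp(T\sup_Z h_X+o(T))$.
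\end{Prop}

Normalized Liouville measure is the unique measure of maximal entropy, and entropy is upper semicontinuous. So Proposition \ref{prop: kifer}, applied to a hyperbolic surface $Y$, recovers the equidistribution of closed geodesics: for any neighborhood of $L_Y/(\pi^2|\chi|)$, there are $e^{R+o(R)}$ closed geodesics with $\ell_Y(\gamma)\leq R$ and $\gamma/\ell_Y(\gamma)$ in that neighborhood.

\paragraph{Joining loops.} Fix a base point $o$, so that elements of $\Gamma$ are classes of loops at $o$. A \textit{double point} of a curve is an unordered pair of distinct parameters with the same image. Suppose a curve with $k$ double points represents a nontrivial power of a closed geodesic $\gamma$. Lifts with linked endpoints must meet, so $i(\gamma,\gamma)\leq 2k$. Hence, for $T\geq1$,
\begin{equation}\label{eq: classes}
\#\left\{\begin{array}{c}\text{nontrivial conjugacy classes of length}\leq T\text{ having a}\\ \text{representative with at most }\epsilon T^2/2\text{ double points}\end{array}\right\}\leq cT\,P_\epsilon(T).
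\end{equation}
The next lemma is a form of the specification property.

\begin{Lem}\label{lem: join}
There is a finite set $S\subset\Gamma$ with the following property. To each tuple $(\phi_1,\dots,\phi_m)\in\Gamma^m$, $m\geq1$, one can assign an element
$$
w=\phi_1s_1\cdots\phi_ms_m\neq1,\qquad s_j\in S,
$$
so that, for $N\geq m$, each conjugacy class of length at most $N$ arises from at most $(cN/m)^m$ tuples in $\Gamma^m$.
\end{Lem}

\begin{proof}
Choose $\vartheta>0$ so small that every bi-infinite broken geodesic in $\mathbb H$ with sides of length at least $\sys(X)$ and turning angles at most $\vartheta$ is a quasigeodesic whose vertices lie within distance one of a geodesic and project to it in order. The pairs of fixed points of elements of $\Gamma$ are dense in $S^1\times S^1$. By compactness, there is a finite set $S$ of nontrivial geodesic loops at $o$ whose initial and final directions approximate any prescribed pair to within $\vartheta$.

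Choose $s_j$ to match the final direction of $\phi_j$ and the initial direction of $\phi_{j+1}$, with indices modulo $m$. For a trivial $\phi_j$, use one arbitrary vector as both directions. Then $w\neq1$, and the points $p_j=\phi_1s_1\cdots\phi_js_j\,\tilde o$, $0\leq j\leq m$, lie within distance one of the axis of $w$, in order. Here $\tilde o$ is the base point of $\mathbb H$.

Now fix a representative of the conjugacy class, and parametrize its axis by arclength. After translating by an element of $\Gamma$, the points $p_j$ lie along this axis, and their projections form a nondecreasing sequence in $[0,2N]$. There are at most $(cN/m)^m$ choices for the integer parts of the first $m$ projections. Given these, there are at most $c^m$ choices for $p_0,\dots,p_{m-1}$, and $p_m$ is determined by $p_0$. The points determine the products $\phi_js_j$, which leaves $|S|^m$ choices for the tuple.
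\end{proof}

\textbf{Proof of Theorem \ref{thm: count}.} \textit{Lower bound for $P'_\epsilon$.} Take $\lambda\geq1$ with $\lambda^2\pi^2|\chi|\epsilon>1$, and $Y$ as in \eqref{eq: family}. Let $\lambda'>\lambda$. If $\gamma/\ell_Y(\gamma)$ is close enough to $L_Y/(\pi^2|\chi|)$, then $\ell_X(\gamma)\leq\lambda'\ell_Y(\gamma)$ and $i(\gamma,\gamma)\leq\epsilon\,\ell_X(\gamma)^2$. Equidistribution on $Y$ gives $P'_\epsilon(T)\geq e^{T/\lambda'+o(T)}$. The supremum of $1/\lambda'$ over all these choices is $\min\{1,\pi\sqrt{|\chi|\epsilon}\}$.

\textit{Upper bound for $P'_\epsilon$.} For an invariant probability measure $\mu$, let $\bar\mu$ be the average of $\mu$ and its flip. The flip conjugates the flow to its inverse, so $\bar\mu$ is a current with the same entropy as $\mu$. The set $\{\mu : i(\bar\mu,\bar\mu)\leq\epsilon\}$ is closed. Theorem \ref{thm: main} and Proposition \ref{prop: kifer} now give $P'_\epsilon(T)\leq\exp(\pi\sqrt{|\chi|\epsilon}\,T+o(T))$.

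\textit{Upper bound for $P_\epsilon$.} Fix $\sigma\in(0,1)$ and $n\geq1$. Sorting geodesics by the interval $(\sigma^{j+1}T,\sigma^jT]$ that contains their length, we find
$$
P_\epsilon(T)\leq e^{\sigma^nT+o(T)}+\sum_{j=0}^{n-1}P'_{\epsilon\sigma^{-2j-2}}(\sigma^jT).
$$
So the growth rate is at most $\max\{\sigma^n,\pi\sqrt{|\chi|\epsilon}/\sigma\}$. Let $n\to\infty$, and then $\sigma\to1$. The rate is also at most one, by Huber's theorem.

\textit{Upper bound for $P''_\epsilon$.} Let $\gamma$ be a sum of $m$ distinct closed geodesics counted by $P''_\epsilon(T)$. For each $r$, only finitely many closed geodesics have length at most $r$, and at most $T/r$ components of $\gamma$ are longer. Hence $m=o(T)$, uniformly in $\gamma$.

Orient the components and connect them to $o$ by shortest segments. This gives a tuple $(\phi_1,\dots,\phi_m)$ that determines $\gamma$. The element $w$ of Lemma \ref{lem: join} is represented by $\gamma$ together with $3m$ geodesic segments of bounded length. After a small perturbation, these segments add $O(mT+m^2)=o(T^2)$ double points and $o(T)$ length. Also $(cT/m)^m=e^{o(T)}$. By \eqref{eq: classes}, for any $\delta>0$,
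$$
P''_\epsilon(T)\leq e^{o(T)}P_{\epsilon+\delta}((1+\delta)T).
$$
Letting $\delta\to0$ completes the proof. The same bound applies if the components are oriented, since $2^m=e^{o(T)}$.
\qed

\paragraph{Frames and chords.} We turn to Theorem \ref{thm: types}. The plan is to remove a small number of long spirals from a curve and to apply Theorem \ref{thm: count} to what remains.

Given a geodesic pants decomposition of a hyperbolic surface, take disjoint collars around its curves, bounded by equidistant curves. Cut the rest of the surface along the seams into hexagons. We call the result a \textit{frame}, and its collars and hexagons \textit{cells}. Fix one frame on $X$ for each of the finitely many topological types of pants decomposition, and identify each hexagon with a round Euclidean disk.

A \textit{chord} is a straight segment in one of these disks, or a geodesic arc in a collar, with both endpoints on the boundary of the cell. The \textit{winding} $n\in\mathbb R$ of a chord in a collar is the total change along it of the angular coordinate in $\mathbb R/\mathbb Z$. Chords that traverse a given collar are all measured starting from the same side. Chords in hexagons have winding $0$. The \textit{size} of a path made of chords is the sum of $1+|n|$ over its chords. A path of size $N$ is homotopic, with fixed endpoints, to a path of length at most $cN$.

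The universal cover of each cell is convex. Two chords in it with distinct endpoints meet once if their endpoints are linked, and are disjoint otherwise. Counting the linked translates gives the following facts, for arcs with distinct endpoints.
\begin{enumerate}
\item[(a)] Replacing arcs in a cell by the homotopic chords with the same endpoints does not increase the number of double points.
\item[(b)] Chords with windings $n$ and $n'$ meet at most $1+|n|+|n'|$ times.
\item[(c)] Two chords traversing the same collar meet at least $|n-n'|-1$ times.
\item[(d)] Two chords with all endpoints on the same side of a collar meet at least $\min(|n|,|n'|)-1$ times. One such chord has at least $|n|-1$ double points.
\end{enumerate}

\begin{Lem}\label{lem: normal}
Let $\gamma$ be a non-simple closed geodesic with $i(\gamma,\gamma)\leq K$. Some curve in the mapping class group orbit of $\gamma$ is made of chords of one of the fixed frames, has at most $K/2$ double points, and satisfies
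\begin{equation}\label{eq: squares}
\sum_{r=0}^\infty m_r^2\leq cK,
\end{equation}
where $m_r$ is the number of its chords with $|n|\geq r$.
\end{Lem}

\begin{proof}
By \cite[Thm.~1.2]{AS} (see also \cite{AGPS}), there is a hyperbolic metric $Y$ with $\ell_Y(\gamma)\leq c\sqrt K$. Take a Bers pants decomposition of $Y$, and form a frame from its standard collars, each narrowed by a small fixed amount. By the collar lemma and the hexagon formulas \cite{Bus}, the sides of the hexagons have bounded length, and the injectivity radius along them is bounded below. These bounds depend only on $g$. Each side is geodesic or equidistant from a geodesic. So, after a small perturbation to general position, the frame cuts the $Y$-geodesic $\gamma$ into at most $c\sqrt K$ arcs.

Map this frame homeomorphically to a fixed frame on $X$, and replace the arcs by chords. By (a), there are at most $K/2$ double points, and $m_0\leq c\sqrt K$. By composing the homeomorphism with Dehn twists, we can arrange that in each collar a median of the windings of the traversing chords lies in $[0,1]$.

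Each collar contains three families of chords: those that traverse it, and those that return to either side. There are $9g-9$ families in all. So it suffices to show that $\sum_{r\geq1}\mu_r^2\leq cK$, where $\mu_r$ counts the chords with $|n|\geq r$ in a single family. Let $n_1,\dots,n_t$ be the windings in that family. For a returning family, (d) gives
$$
\sum_{r\geq1}\mu_r^2\leq\sum_{j,k}\min(|n_j|,|n_k|)\leq K+t^2\leq cK.
$$
For a traversing family, the choice of median and (c) give
$$
\frac t2\sum_j(|n_j|-1)\leq\sum_{j,k}|n_j-n_k|\leq K+t^2.
$$
Hence $\sum_{r\geq1}\mu_r^2\leq t\sum_j|n_j|\leq cK$.
\end{proof}

\textbf{Proof of Theorem \ref{thm: types}.} The lower bound is \cite[Prop.~3.1]{AS}, whose proof uses the same normalization of $i(\gamma,\gamma)$ as ours. Simple curves form finitely many orbits. For the upper bound, it therefore suffices to count the free homotopy classes of the curves given by Lemma \ref{lem: normal}.

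Fix $\delta\in(0,1/10)$; the constants $c$ below do not depend on $\delta$. Since $\sum 1/r$ diverges, \eqref{eq: squares} shows that there is $R_\delta$, independent of $K$ and of the curve, such that some integer $R\in[1,R_\delta]$ satisfies
$$
m:=m_R\leq\delta\sqrt{K/R}.
$$
There are $O(R_\delta\sqrt K)$ choices for the frame, $R$ and $m$, so we may fix them. Delete the $m$ chords with $|n|\geq R$. By \eqref{eq: squares} and the Cauchy--Schwarz inequality, the remaining chords have total size at most
$$
2\sum_{r=0}^{R-1}m_r\leq N:=c\sqrt{RK}.
$$
If $m=0$, the curve has a representative of length at most $cN$, and it is counted in \eqref{eq: w} below. Suppose that $m\geq1$. Joining the cut points to $o$ by shortest segments, we write the curve as $\phi_1\psi_1\cdots\phi_m\psi_m$. Here $\phi_j\in\Gamma$ comes from the $j$-th remaining arc, and $\psi_j\in\Gamma$ from the $j$-th deleted chord, whose winding we call $n_j$.

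\textit{Counting the $\psi_j$.} We have $\psi_j=\zeta_j\xi_j^{k_j}\zeta_j'$, where $\zeta_j,\xi_j,\zeta_j'$ lie in a fixed finite subset of $\Gamma$ and $k_j$ is an integer with $|k_j|\leq|n_j|$. By \eqref{eq: squares}, the $l$-th largest of the numbers $|k_j|$ is at most $cK/l^2$. Using $m!\geq(m/e)^m$, we get
$$
\prod_{j=1}^m(1+|k_j|)\leq M:=(cK/m^2)^m.
$$
The number of integer tuples satisfying this inequality is at most
$$
M^2\Big(\sum_{k\in\mathbb Z}(1+|k|)^{-2}\Big)^m\leq3^mM^2.
$$
Since $m\leq\delta\sqrt K$, the number of possible tuples $(\psi_j)$ is at most
$$
(cK/m^2)^{2m}\leq\exp\big(c\,\delta\log(1/\delta)\sqrt K\big).
$$

\textit{Counting the $\phi_j$.} Let $w$ be the element assigned to $(\phi_j)$ by Lemma \ref{lem: join}. It is represented by the $m$ remaining arcs, joined by $m$ paths of bounded length. We may take these paths to be made of chords in general position and to have bounded size. By (b), they add at most $cmN\leq c\delta K$ double points. So the class of $w$ has length at most $cN$ and a representative with at most $(1+c\delta)K/2$ double points.

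Put $T=c\sqrt{R_\delta K}$ and $\epsilon=(1+c\delta)K/T^2$, and note that $\epsilon$ does not depend on $K$. By \eqref{eq: classes} and Theorem \ref{thm: count}, the number of such classes is at most
\begin{equation}\label{eq: w}
\exp\Big(\pi\sqrt{|\chi|(1+c\delta)K}+o(\sqrt K)\Big).
\end{equation}
By Lemma \ref{lem: join}, the number of tuples $(\phi_j)$ giving each class is at most
$$
(cN/m)^m\leq\exp\Big(\delta\sqrt{K/R}\,\log(cR/\delta)\Big)\leq\exp\big(c\,\delta\log(1/\delta)\sqrt K\big).
$$

Multiplying these estimates, we obtain
$$
\limsup_{K\to\infty}\frac{\log\mathcal O(K)}{\sqrt K}\leq\pi\sqrt{|\chi|(1+c\delta)}+c\,\delta\log(1/\delta).
$$
The theorem follows on letting $\delta\to0$.
\qed

\end{document}
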